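\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\C{{\mathcal C}}
\def\U{{\mathcal U}}
\def\X{{\mathcal X}}
\def\Orb{{\rm Orb}}
\def\Diff{{\rm Diff}}
\def\Fix{{\rm Fix}}

\begin{document}

\title[Creation of heteroclinic cycles]{A counterexample to the $C^1$ connecting lemma for heteroclinic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On every closed manifold of dimension at least three we construct a smooth diffeomorphism, all of whose periodic points are hyperbolic, with two saddles whose homoclinic classes share a non-periodic orbit, such that no $C^1$-small perturbation has a heteroclinic cycle between these saddles. This answers negatively the problem of creating heteroclinic cycles, which Gan and Wen answered affirmatively for generic diffeomorphisms. It also shows that the global connecting lemma does not extend to pseudo-orbits. The obstruction persists in one-parameter families, and in dimension three it occurs densely in an open set of diffeomorphisms.
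\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a $C^1$ diffeomorphism of a closed manifold $M$. Two hyperbolic periodic points $p$ and $q$ form a \emph{heteroclinic cycle} if
$$
W^u(\Orb(p))\cap W^s(\Orb(q))\neq\emptyset
\quad\textrm{and}\quad
W^u(\Orb(q))\cap W^s(\Orb(p))\neq\emptyset .
$$
Cycles are the basic mechanism by which different saddles come to lie in one piece of the dynamics, and $C^1$ perturbation theory is largely concerned with creating such intersections. For a single intersection the theory is satisfactory. By Hayashi's connecting lemma \cite{H97}, in the form given in \cite{WX00,A01}, if the closures of $W^u(\Orb(p))$ and $W^s(\Orb(q))$ share a non-periodic point, then these manifolds can be made to meet by an arbitrarily $C^1$-small perturbation.

A cycle requires two intersections at the same time, and the perturbation which produces the first one may destroy the hypothesis needed for the second. This leads to the following problem, see \cite{GW03}.

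\begin{problem}
Assume that each of the sets
$$
\overline{W^u(\Orb(p))}\cap \overline{W^s(\Orb(q))},\qquad
\overline{W^u(\Orb(q))}\cap \overline{W^s(\Orb(p))}
$$
contains a non-periodic point. Is $f$ a $C^1$-limit of diffeomorphisms for which the continuations of $p$ and $q$ form a heteroclinic cycle?
\end{problem}

The \emph{homoclinic class} $H(p,f)$ is the closure of the set of transverse intersections of $W^s(\Orb(p))$ with $W^u(\Orb(p))$. It is a transitive set. The hypothesis of the Problem holds whenever $H(p,f)\cap H(q,f)$ contains a non-periodic point. So the Problem asks in particular whether two homoclinic classes which meet can always be joined by a cycle. The known results point to a positive answer.
\begin{itemize}
\item Gan and Wen \cite{GW03} proved that the answer is positive for $C^1$-generic $f$. Generically, two homoclinic classes are disjoint or equal \cite{CMP03}.
\smallskip
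\item If the periodic points of $f$ are hyperbolic and $x$ can be joined to $y$ by $\varepsilon$-pseudo-orbits for every $\varepsilon>0$, then a $C^1$-small perturbation puts $y$ on the forward orbit of $x$. This is the connecting lemma for pseudo-orbits of Bonatti and Crovisier \cite{BC04}.
\smallskip
\item Under the same assumption, every weakly transitive set of $f$ is a Hausdorff limit of periodic orbits of diffeomorphisms converging to $f$. This is Crovisier's global connecting lemma \cite{C06}. For generic $f$, he deduced the same conclusion for all chain transitive sets.
\end{itemize}

In this paper we show that the answer is nevertheless negative. We obtain a property stronger than the absence of cycles.

\begin{definition}\label{d.inc}
Two hyperbolic periodic points $p,q$ of $f$ are \emph{incompatible} if there are neighborhoods $V_p$ of $p$ and $V_q$ of $q$, and a $C^1$ neighborhood of $f$, such that no diffeomorphism in this neighborhood has both a forward orbit going from $V_p$ to $V_q$ and a forward orbit going from $V_q$ to $V_p$.
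\end{definition}

\begin{theoremalph}\label{TA}
Let $M$ be a closed manifold of dimension $d\ge 3$. There is a $C^\infty$ diffeomorphism $f$ of $M$, all of whose periodic points are hyperbolic, with two fixed saddles $p,q$ of stable index $d-1$ such that
\begin{enumerate}
\item $H(p,f)\cap H(q,f)$ contains a non-periodic point;
\smallskip
\item $p$ and $q$ are incompatible.
\end{enumerate}
In particular, for every $g$ in a $C^1$ neighborhood of $f$, the continuations of $p$ and $q$ do not form a heteroclinic cycle.
\end{theoremalph}

The construction rests on two observations.
\begin{itemize}
\item The two classes can be placed on opposite sides of an invariant hypersurface, so that they communicate only along one heteroclinic orbit. This orbit goes from a saddle which contracts the normal direction to a saddle which expands it.
\smallskip
\item After a perturbation the hypersurface may disappear. However, two orbits which follow the heteroclinic orbit together cannot exchange their order in the normal direction. Hence all the orbits which change sides do so in the same direction.
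\end{itemize}
We use one non-periodic orbit for both conditions of the Problem. We also need three independent directions, and we make no claim about surfaces.

\smallskip
The diffeomorphism of Theorem \ref{TA} satisfies the assumption on periodic points made in \cite{BC04} and in \cite{C06}. The next result says that these two connecting lemmas have no common generalization. It also says that Ma\~n\'e's ergodic closing lemma \cite{M82} does not extend, as a perturbation statement, to the non-ergodic measures of a chain transitive set. This should be compared with \cite{ABC11}, where every invariant measure on an isolated transitive set of a generic diffeomorphism is approximated by periodic measures.

\begin{theoremalph}\label{TB}
For $f,p,q$ as in Theorem \ref{TA}, the set $\Lambda=H(p,f)\cup H(q,f)$ is chain transitive. Yet for every sequence $g_n\to f$ in the $C^1$-topology,
\begin{enumerate}
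\item $\Lambda$ is not a Hausdorff limit of periodic orbits of $g_n$;
\smallskip
\item $\frac12(\delta_p+\delta_q)$ is not a weak$^*$ limit of ergodic measures of $g_n$.
\end{enumerate}
\end{theoremalph}

By the generic results above, such examples form a meager set. They are however not very degenerate: a single real equation produces them. Below, $p_g$ and $q_g$ denote continuations.

\begin{theoremalph}\label{TC}
Let $M$ be a closed manifold of dimension $d\ge 3$.
\begin{enumerate}
\item\label{C1} There are an open set $\U\subset \Diff^1(M)$, incompatible fixed saddles $p_g,q_g$ of every $g\in\U$, and a continuous function $\tau:\U\to\RR$ such that
\begin{align*}
W^u(p_g)\cap W^s(q_g)\neq\emptyset &\iff \tau(g)>0,\\
W^u(q_g)\cap W^s(p_g)\neq\emptyset &\iff \tau(g)<0 .
\end{align*}
If $\tau(g)=0$, then $H(p_g,g)\cap H(q_g,g)$ contains a non-periodic point. The function $\tau$ changes sign along a smooth arc in $\U$, so that it vanishes somewhere on every nearby arc.
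\smallskip
\item\label{C2} If $d=3$, there is a non-empty open subset of $\Diff^1(M)$ with a dense subset whose elements have only hyperbolic periodic points, and have two incompatible saddles whose homoclinic classes share a non-periodic point.
\end{enumerate}
\end{theoremalph}

We mention the earlier examples which are closest to ours.
\begin{itemize}
\item D\'{\i}az and Santoro \cite{DS04} constructed distinct homoclinic classes which meet at a saddle-node. D\'{\i}az and Rocha \cite{DR07} studied classes which collide at a heterodimensional cycle. The new feature here is that no perturbation joins the two saddles in both directions.
\smallskip
\item The idea of recording the side from which a quasi-transverse heteroclinic orbit is approached appears in the study of twisted cycles by Bonatti, D\'{\i}az and Kiriki \cite{BDK12}, and in the fragile cycles of Bonatti and D\'{\i}az \cite{BD12}. In those works a cycle is given, and the question is whether it can be made robust.
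\smallskip
\item Item (\ref{C2}) of Theorem \ref{TC} is obtained by inserting our model in the construction of universal dynamics of Bonatti and D\'{\i}az \cite{BD02}.
\end{itemize}

\medskip
Here is the plan of the paper. Section \ref{s.pre} fixes notation and lists the general results that we need. The model is built in Section \ref{s.model}. In Section \ref{s.oneway} we show that orbits can cross it in only one direction. Section \ref{s.unfold} describes the unfolding of the heteroclinic orbit, and Section \ref{s.main} contains the proofs of Theorems \ref{TA}, \ref{TB} and \ref{TC}. Proposition \ref{p.ks} is proved in Appendix \ref{appendix}.

\section{Preliminary}\label{s.pre}

\subsection{Notation}
A compact invariant set is \emph{chain transitive} if, for every $\varepsilon>0$, any two of its points are joined by an $\varepsilon$-pseudo-orbit contained in it.

Fix $d\ge3$. We write the points of $\RR^d=\RR^{d-2}\times\RR\times\RR$ as $\zeta=(x,t,y)$, with $x=(x_1,x')$ and $x'\in\RR^{d-3}$. The middle coordinate of $\zeta$ is denoted by $t(\zeta)$. Vectors are written accordingly as $v=(v^s,v^c,v^u)$. We use the maximum norm
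$$
\|v\|=\max\{|v^s|,|v^c|,|v^u|\},
$$
where $|v^s|$ is the maximum norm of $\RR^{d-2}$, and the associated operator norm. The \emph{unstable cone} is
$$
\C=\big\{v:\ |v^u|>10\max\{|v^s|,|v^c|\}\big\}.
$$
A \emph{$u$-curve} is a compact $C^1$ arc whose non-zero tangent vectors belong to $\C$. It is a graph over an interval of the $y$-axis. Since the two components of $\C$ are convex, the difference of two distinct points of a $u$-curve belongs to $\C$.

\subsection{Three general results}
The first result is the disk theorem.

\begin{lemma}\cite{P60}\label{l.disk}
Let $F$ be an orientation-preserving $C^\infty$ diffeomorphism of $\RR^d$ and let $D\subset\RR^d$ be compact. There is a smooth isotopy $(\Phi_r)_{r\in[0,1]}$, supported in a ball, with $\Phi_0={\rm Id}$ and $\Phi_1=F$ on $D$.
\end{lemma}

The second one is a relative form of the Kupka--Smale theorem for periodic points. A proof is included in Appendix \ref{appendix}.

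\begin{proposition}\label{p.ks}
Let $r\in\{1,\infty\}$, let $f\in\Diff^r(M)$, and let $Z$ be a compact invariant set which contains only finitely many periodic points, all of them hyperbolic. Then $f$ is a $C^r$-limit of diffeomorphisms which coincide with $f$ on $Z$ and have only hyperbolic periodic points.
\end{proposition}

The third one is used only for Item (\ref{C2}) of Theorem \ref{TC}.

\begin{proposition}\cite{BD02,BDP03}\label{p.id}
On every closed $3$-manifold there is a non-empty open subset $\mathcal O$ of $\Diff^1(M)$ such that the diffeomorphisms having a periodic point whose derivative at the period is the identity are dense in $\mathcal O$.
\end{proposition}

\section{Construction of the model}\label{s.model}

\subsection{A degenerate map}
We choose the following $C^\infty$ functions on $\RR$.
\begin{itemize}
\item A function $\varphi_0$ with values in $[-11,11]$ such that
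$$
\varphi_0(y)=10y\ \textrm{ on }[-1,1],\qquad \varphi_0(y)=15-2y\ \textrm{ on }[4,6],
$$
and such that $\varphi_0\le-10$ on $(-\infty,-1]$, $\varphi_0\ge 7$ on $[1,4]$, and $2\le\varphi_0\le3$ on $[6,+\infty)$.
\smallskip
\item A function $\varphi_1$ with values in $[-11,11]$, equal to $\varphi_0$ outside $(5.5,6)$, such that $\varphi_1(y)=-20(y-5.75)$ on $[5.65,5.85]$.
\smallskip
\item An odd function $K$ with $\frac14\le K'\le\frac32$ such that
$$
K(t)=\tfrac32t\ \textrm{ for }|t|\le1,\qquad K(t)=2+\tfrac14(t-2)\ \textrm{ for }t\ge\tfrac32 .
$$
It exists because the prescribed mean slope on $[1,\frac32]$ is $\frac34$.
\smallskip
\item Functions $\beta,\chi$ with values in $[0,1]$ such that $\beta(t)=0$ for $|t|\le1$, $\beta(t)=1$ for $|t|\ge\frac32$, $\chi(y)=0$ for $y\le2$, and $\chi(y)=1$ for $y\ge3$.
\end{itemize}
Put
\begin{align*}
\varphi(t,y)&=(1-\beta(t))\varphi_0(y)+\beta(t)\varphi_1(y),\\
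k(t,y)&=(1-\chi(y))\,t/2+\chi(y)K(t),
\end{align*}
and define
$$
F_0(x,t,y)=\big(0,\,k(t,y),\,\varphi(t,y)\big).
$$
We work in the box
$$
D=\{|x|\le\tfrac14,\ |t|\le3,\ |y|\le12\},
$$
and we distinguish in it the convex sets
\begin{align*}
A&=D\cap\{|y|\le1\}, & B&=D\cap\{|y-5|\le1\},\\
B_0&=B\cap\{|t|\le1\}, & B_1&=B\cap\{|y-5|\le\tfrac12\}.
\end{align*}
On three of them $F_0$ has a product form:
\begin{equation}\label{e.product}
F_0(x,t,y)=
\begin{cases}
(0,\ t/2,\ 10y) & \textrm{on } A,\\
(0,\ 3t/2,\ 15-2y) & \textrm{on } B_0,\\
(0,\ K(t),\ 15-2y) & \textrm{on } B_1.
\end{cases}
\end{equation}

\subsection{Admissible diffeomorphisms}
Identify a neighborhood of $D$ with an open subset of $M$ by a smooth chart, and fix $\delta=10^{-3}$.

\begin{definition}
A $C^1$ diffeomorphism $g$ of $M$ is \emph{admissible} if $g(D)$ lies in the chart and
$$
\sup_D\|g-F_0\|<\delta,\qquad \sup_D\|Dg-DF_0\|<\delta .
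$$
\end{definition}

This is a $C^1$-open condition. It gives the following control of itineraries.

\begin{lemma}\label{l.trap}
Let $g$ be admissible and put $T=D\setminus(A\cup B)$. Then
$$
g(D)\subset{\rm int}\,D,\qquad g(T)\subset T,\qquad g(B_0)\cap A=\emptyset .
$$
\end{lemma}

\begin{proof}
On $D$ we have $|k|\le\frac94$ and $|\varphi|\le11$, which gives the first inclusion. On $T$ we have $\varphi=\varphi_0$, with values in $[-11,-10]\cup[2,3]\cup[7,11]$. This set is at distance $1$ from $[-1,1]\cup[4,6]$, so $g(T)\subset T$. Finally $\varphi\ge3$ on $B_0$.
\end{proof}

To obtain an admissible diffeomorphism, we thicken $F_0$ in the manner of the H\'enon map. Let $\varepsilon=10^{-5}$ and
$$
F(x,t,y)=\big((\varepsilon y,\varepsilon x'),\ k(t,y),\ \varphi(t,y)-\varepsilon x_1\big).
$$
Since $\partial_tk\ge\frac14$, a point of $\RR^d$ determines successively the coordinates $y,x',t,x_1$ of a unique preimage. The Jacobian of $F$ equals $\varepsilon^{d-1}\partial_tk>0$. Thus $F$ is an orientation-preserving diffeomorphism of $\RR^d$.

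Let $\Phi_1$ be given by Lemma \ref{l.disk}. Embed $\RR^d$ as an open subset of $M$, and let $f_0$ be the extension of $\Phi_1$ by the identity. On $D$ we have $\|F-F_0\|\le12\varepsilon$ and $\|DF-DF_0\|\le\varepsilon$. Hence $f_0$ is an admissible $C^\infty$ diffeomorphism.

\section{One-way passage across the model}\label{s.oneway}

In this section $g$ is an arbitrary admissible diffeomorphism. An orbit segment $\zeta_0,\dots,\zeta_N$ of $g$ contained in $A\cup B$ is called \emph{rising} if $t(\zeta_0)\le-1$ and $t(\zeta_N)\ge1$. It is called \emph{falling} if $t(\zeta_0)\ge1$ and $t(\zeta_N)\le-1$. Our goal is the following result.

\begin{theorem}\label{t.oneway}
An admissible diffeomorphism cannot have both a rising segment and a falling segment.
\end{theorem}

Let us first draw the consequence that we need. Put
$$
V^-={\rm int}\,B\cap\{t<-1\},\qquad V^+={\rm int}\,B\cap\{t>1\}.
$$

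\begin{corollary}\label{c.oneway}
For an admissible diffeomorphism, an orbit segment from $V^-$ to $V^+$ is rising and an orbit segment from $V^+$ to $V^-$ is falling. Hence segments of these two kinds do not coexist.
\end{corollary}

\begin{proof}
By Lemma \ref{l.trap} such a segment stays in $D$. It cannot meet $T$, because $T$ is forward invariant and the segment ends in $B$. Now apply Theorem \ref{t.oneway}.
\end{proof}

\subsection{Comparison of two orbits}
Two orbit segments $(\zeta_j)$ and $(\zeta'_j)$, indexed by the same interval of integers, are \emph{parallel} if, for every $j$ except the last one, one of the sets $A,B_0,B_1$ contains both $\zeta_j$ and $\zeta'_j$. We then put $v_j=\zeta_j-\zeta_j'$. These three sets are convex. Integrating $Dg$ along the segment from $\zeta_j'$ to $\zeta_j$ and using (\ref{e.product}), we get
\begin{equation}\label{e.diff}
\big\|v_{j+1}-(0,\ \kappa_jv_j^c,\ \lambda_jv_j^u)\big\|\le\delta\|v_j\|,
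\end{equation}
where $0<\kappa_j\le\frac32$ and $|\lambda_j|\ge2$. Moreover $\kappa_j=\frac12$ if both points are in $A$, and $\kappa_j=\frac32$ if both are in $B_0$. The same inequality holds for a tangent vector at a point of $A\cup B_0\cup B_1$ and its image by $Dg$.

\begin{lemma}\label{l.cone}
For parallel segments, $v_j\in\C$ implies $v_{j+1}\in\C$ and $\|v_{j+1}\|\ge1.9\|v_j\|$. The same holds for tangent vectors. In particular, if two infinite forward orbits are parallel, then no $v_j$ belongs to $\C$.
\end{lemma}

\begin{proof}
If $v_j\in\C$, then $\|v_j\|=|v_j^u|$. By (\ref{e.diff}),
$$
|v_{j+1}^u|\ge1.999|v_j^u|,\qquad \max\{|v^s_{j+1}|,|v^c_{j+1}|\}\le0.151|v_j^u| .
$$
This proves the first two assertions. The last one follows since $D$ is bounded.
\end{proof}

The next lemma expresses the preservation of order in the central direction.

\begin{lemma}\label{l.sign}
Let $(\zeta_j)$ and $(\zeta_j')$, $j_0\le j\le j_1$, be orbit segments such that for each $j<j_1$ the two points are both in $A$ or both in $B_0$. Assume that
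$$
v^c_{j_0}\neq0,\qquad |v^s_{j_0}|\le|v^c_{j_0}|,\qquad v_{j_1}\notin\C .
$$
Then $\|v_j\|\le10|v_j^c|$ for $j_0\le j\le j_1$, and for $j_0\le j<j_1$ we have
$$
\frac{v^c_{j+1}}{v^c_j}\in
\begin{cases}
[0.49,\,0.51] & \textrm{if }\zeta_j\in A,\\
[1.49,\,1.51] & \textrm{if }\zeta_j\in B_0 .
\end{cases}
$$
In particular, all the numbers $v_j^c$ have the same sign.
\end{lemma}

\begin{proof}
Since $v_{j_1}\notin\C$, Lemma \ref{l.cone} shows that no $v_j$ belongs to $\C$. Assume by induction that $v_j^c\neq0$ and $|v_j^s|\le|v_j^c|$. Then $v_j\notin\C$ gives $\|v_j\|\le10|v_j^c|$. If $j<j_1$, inequality (\ref{e.diff}) yields
$$
|v_{j+1}^c-\kappa_jv_j^c|\le0.01|v_j^c|,\qquad |v_{j+1}^s|\le0.01|v_j^c| .
$$
As $\kappa_j\in\{\frac12,\frac32\}$, we obtain the stated ratio and the induction hypothesis at time $j+1$.
\end{proof}

\subsection{Proof of Theorem \ref{t.oneway}}
We first put rising and falling segments in a normal form.

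\begin{lemma}\label{l.normal}
After a shift of the indices, every rising segment contains a sub-segment $\zeta_{-m},\dots,\zeta_n$, with $m\ge1$ and $n\ge0$, such that
\begin{enumerate}[\rm(i)]
\item $\zeta_j\in A$ for $j<0$, and $\zeta_j\in B_0$ for $j\ge0$;
\smallskip
\item $t(\zeta_{-m})\le-1$ and $t(\zeta_n)\ge0.6$;
\smallskip
\item $t(\zeta_j)\le2\delta$ for $j\le0$, and $t(\zeta_j)\ge-2\delta$ for $j\ge0$.
\end{enumerate}
The same holds for falling segments, with $t$ replaced by $-t$.
\end{lemma}

\begin{proof}
Take a shortest rising sub-segment $\zeta_0,\dots,\zeta_N$ and write $t_j=t(\zeta_j)$. Then $|t_j|<1$ for $0<j<N$. We have $t_1\le-\frac12+\delta$ if $\zeta_0\in A$, and $t_1\le-\frac32+\delta$ if $\zeta_0\in B$. So $N\ge2$ and $\zeta_0\in A$. If $\zeta_{N-1}$ were in $A$, we would have $t_N\le\frac12+\delta$. So $\zeta_{N-1}\in B_0$ and $t_{N-1}\ge\frac23(1-\delta)>0.6$.

Each of the points $\zeta_1,\dots,\zeta_{N-1}$ is in $A$ or in $B_0$, and by Lemma \ref{l.trap} a point of $B_0$ is never followed by a point of $A$. Drop $\zeta_N$ and give the index $0$ to the first point in $B_0$. We obtain (i) and (ii).

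For $j<0$ we have $t_{j+1}\le\frac12t_j+\delta$, which gives the first part of (iii) by induction. For $0\le j<n$ we have $t_{j+1}\le\frac32t_j+\delta$. Hence $t_j<-2\delta$ would imply $t_{j+1}<-2\delta$, and eventually $t_n<0$, contrary to (ii). The proof for falling segments is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.oneway}]
Suppose that both kinds of segments exist. Lemma \ref{l.normal} gives $\zeta_{-m},\dots,\zeta_n$ from a rising segment and $\zeta'_{-m'},\dots,\zeta'_{n'}$ from a falling one. Put
$$
j_0=-\min\{m,m'\},\qquad j_1=\min\{n,n'\}.
$$
By (i), for $j_0\le j\le j_1$ the points $\zeta_j,\zeta_j'$ are both in $A$ or both in $B_0$.

One of the two segments begins at time $j_0$. Applying (ii) to it and (iii) to the other one, we get $v^c_{j_0}\le-1+2\delta$. Also $|v_{j_0}^s|\le\frac12$, since both points are in $D$. In the same way, one of the two segments ends at time $j_1$, and so $v^c_{j_1}\ge0.6-2\delta$. Both points are then in $B$, so $|v_{j_1}^u|\le2$ and $v_{j_1}\notin\C$.

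Lemma \ref{l.sign} now says that $v^c_{j_0}$ and $v^c_{j_1}$ have the same sign. This is a contradiction.
\end{proof}

\section{Unfolding of the heteroclinic orbit}\label{s.unfold}

\subsection{Saddles and the splitting function}\label{ss.split}
We say that a $u$-curve \emph{crosses} $A$ if it is contained in $A$ and its $y$-coordinate ranges over $[-1,1]$. Similarly, it \emph{crosses} $B_1$ if it is contained in $B_1$ and its $y$-coordinate ranges over $[4.5,5.5]$.

The map $f_0$ is affine on $A$, on $B_0$, and on each component of $B_1\cap\{|t|\ge\frac32\}$. On $A$ it acts on the coordinates $(x_1,y)$ by
$$
(x_1,y)\mapsto(\varepsilon y,\ 10y-\varepsilon x_1),
$$
and on the other sets by
$$
(x_1,y)\mapsto(\varepsilon y,\ 15-2y-\varepsilon x_1).
$$
Each of these planar maps has one eigenvalue close to $0$, and another one close to $10$ or to $-2$ respectively. Their stable directions satisfy $|dy|\le\varepsilon|dx_1|$ and their unstable directions satisfy $|dx_1|\le\varepsilon|dy|$. With $y_*=15/(3+\varepsilon^2)$ and $x_*=(\varepsilon y_*,0)$, we find four hyperbolic fixed points
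$$
a=(0,0,0),\quad b=(x_*,0,y_*),\quad p=(x_*,-2,y_*),\quad q=(x_*,2,y_*).
$$
The stable index of $a,p,q$ is $d-1$, and that of $b$ is $d-2$. Note that $p\in V^-$ and $q\in V^+$. We single out some pieces of their invariant manifolds.
\begin{itemize}
\item The local unstable manifold of $a$ is a straight $u$-curve in $\{t=0\}$ which crosses $A$. Its image contains a $u$-curve $\gamma^u$ crossing $B_1$.
\smallskip
\item The local stable manifold of $b$ contains an affine disk $\sigma^s\subset\{t=0\}$ which is an almost horizontal graph over $\{|x|\le\frac18\}$. Inside the hyperplane $\{t=0\}$, it meets $\gamma^u$ transversally at a single point $z$.
\smallskip
\item The local unstable manifold of $p$ is a straight $u$-curve in $\{t=-2\}$ which crosses $B_1$. The $y$-range of its image contains $[5.65,5.85]$, and on this part $\varphi=\varphi_1$ is affine with range $[-2,2]$. So its second image contains a $u$-curve $\Gamma^-\subset\{t=-2\}$ crossing $A$. Likewise $W^u(q)$ contains a $u$-curve $\Gamma^+\subset\{t=2\}$ crossing $A$.
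\end{itemize}

Compact parts of invariant manifolds vary continuously in the $C^1$-topology. So there is an open neighborhood $\U$ of $f_0$, consisting of admissible diffeomorphisms and defined by conditions on their restrictions to $D$ only, on which all these objects have continuations with the following properties. First,
$$
a_g\in A,\qquad p_g\in V^-\cap B_1\cap\{t<-\tfrac32\},\qquad q_g\in V^+\cap B_1\cap\{t>\tfrac32\}.
$$
Moreover:
\begin{enumerate}[(U1)]
\item $\Gamma^-_g\subset W^u(p_g)\cap\{t\le-1\}$ and $\Gamma^+_g\subset W^u(q_g)\cap\{t\ge1\}$ are $u$-curves crossing $A$.
\smallskip
\item $\gamma^u_g\subset W^u(a_g)$ is a $u$-curve crossing $B_1$, and $g^{-j}(\gamma^u_g)\subset A\cap\{|t|\le\frac14\}$ for $j\ge1$.
\smallskip
\item $\sigma^s_g\subset W^s(b_g)$ satisfies $g^j(\sigma^s_g)\subset B_1\cap\{|t|\le\frac14\}$ for $j\ge0$.
\smallskip
\item There is a unique pair of points $u_g\in\gamma^u_g$, $s_g\in\sigma^s_g$ with the same coordinates $(x,y)$, and it depends continuously on $g$.
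\end{enumerate}
Property (U4) holds because the projections of $\gamma^u$ and $\sigma^s$ along the $t$-axis are transverse. We define the \emph{splitting function}
$$
\tau(g)=t(u_g)-t(s_g),\qquad g\in\U .
$$
It is continuous, and $\tau(f_0)=0$.

\begin{lemma}\label{l.arc}
There is a smooth arc $(f_r)_{|r|\le r_0}$ in $\U$ with $\tau(f_r)=r$.
\end{lemma}

\begin{proof}
The point $z$ is isolated in the compact set $\{a,b\}\cup\Orb(z)$. Choose a smooth flow $h_r$ supported in a small ball which meets this set only at $z$, and generated near $z$ by $\partial/\partial t$. Put $f_r=h_r\circ f_0$. For small $r$ and all $j\ge1$ we have $f_r^j(z)=f_0^j(z)$ and $f_r^{-j}(h_r(z))=f_0^{-j}(z)$. Hence $s_{f_r}=z$ and $u_{f_r}=h_r(z)$.
\end{proof}

\subsection{Transverse intersections}
From now on $g\in\U$. By Lemma \ref{l.cone} and (\ref{e.product}), the image of a $u$-curve crossing $A$ contains a $u$-curve crossing $A$ and a $u$-curve crossing $B_1$. The image of a $u$-curve crossing $B_1$ contains a $u$-curve crossing $B_1$. Intersecting nested compact arcs, we get the next lemma.

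\begin{lemma}\label{l.itin}
A $u$-curve crossing $A$ (resp. $B_1$) contains a point whose forward orbit stays in $A$ (resp. $B_1$). For every $m\ge1$, a $u$-curve crossing $A$ also contains a point $\zeta$ with $g^j(\zeta)\in A$ for $0\le j<m$ and $g^j(\zeta)\in B_1$ for $j\ge m$.
\end{lemma}

\begin{lemma}\label{l.conv}
Let $\zeta$ be a point of a $u$-curve $\gamma$.
\begin{enumerate}
\item\label{conv1} If the forward orbit of $\zeta$ stays in $A$, then $\zeta\in W^s(a_g)$.
\smallskip
\item\label{conv2} If it stays in $B_1$ and meets $\{t\le-1\}$, then $\zeta\in W^s(p_g)$. If it stays in $B_1$ and meets $\{t\ge1\}$, then $\zeta\in W^s(q_g)$.
\end{enumerate}
In each case $\gamma$ is transverse at $\zeta$ to the stable manifold.
\end{lemma}

\begin{proof}
In case (\ref{conv1}) the orbit of $\zeta$ is parallel to the constant orbit $a_g$. Put $N_j=\max\{|v_j^s|,|v_j^c|\}$. By Lemma \ref{l.cone} we have $\|v_j\|\le10N_j$. Then (\ref{e.diff}) gives $N_{j+1}\le0.51N_j$, so $v_j\to0$.

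In case (\ref{conv2}), write $t_j=t(g^j(\zeta))$ and suppose that $t_i\le-1$. Then $t_{i+1}\le-\frac32+\delta$. Since $K(-\frac32+\delta)+\delta<-\frac32$, we have $t_j<-\frac32$ for all $j\ge i+2$. From that time on the orbit is parallel to $p_g$, with $\kappa_j=\frac14$, and we conclude as before. The case of $q_g$ is symmetric.

By Lemma \ref{l.cone}, the forward iterates of a non-zero vector tangent to $\gamma$ at $\zeta$ are unbounded. So this vector is not tangent to the stable manifold, which has codimension one.
\end{proof}

\begin{proposition}\label{p.zero}
If $\tau(g)=0$, then the non-periodic point $z_g=u_g=s_g$ belongs to $H(p_g,g)\cap H(q_g,g)$. Moreover, $g$ has neither a rising nor a falling segment.
\end{proposition}

\begin{proof}
The point $z_g$ is not periodic, since it lies in $W^u(a_g)\cap W^s(b_g)$. Put $z_j=g^j(z_g)$. By (U2) and (U3), we have $z_j\in A$ for $j<0$, $z_j\in B_0\cap B_1$ for $j\ge0$, and $|t(z_j)|\le\frac14$ for all $j$.

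Fix $m\ge1$. Lemma \ref{l.itin} gives an orbit $(\zeta_j)_{j\ge-m}$ with $\zeta_{-m}\in\Gamma^-_g$, with $\zeta_j\in A$ for $j<0$, and with $\zeta_j\in B_1$ for $j\ge0$. By construction $\zeta_0$ lies on a $u$-curve contained in $W^u(p_g)$. This orbit is parallel to $(z_j)_{j\ge-m}$, so by Lemma \ref{l.cone} no $v_j=\zeta_j-z_j$ belongs to $\C$. Furthermore
$$
-4\le v^c_{-m}\le-\tfrac34,\qquad |v^s_{-m}|\le\tfrac12 .
$$
Hence Lemma \ref{l.sign} applies on $[-m,j_1]$, for every $j_1\ge0$ such that $\zeta_j\in B_0$ for $0\le j<j_1$. Taking $j_1=0$, we get
\begin{equation}\label{e.close}
\|\zeta_0-z_g\|\le40\cdot(0.51)^m .
\end{equation}
As long as $\zeta_j$ stays in $B_0$, the negative number $v_j^c$ is multiplied by at least $1.49$ at each step. So there is a first time $j_1\ge0$ with $|t(\zeta_{j_1})|>1$. At that time $v^c_{j_1}<0$, and therefore $t(\zeta_{j_1})<-1$. By Lemma \ref{l.conv}, the point $\zeta_0$ is a transverse intersection of $W^u(p_g)$ and $W^s(p_g)$. Letting $m\to\infty$ in (\ref{e.close}), we obtain $z_g\in H(p_g,g)$. The same argument with $\Gamma_g^+$ gives $z_g\in H(q_g,g)$.

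Suppose now that $g$ has a rising segment, and let $\zeta_{-m},\dots,\zeta_n$ be given by Lemma \ref{l.normal}. For $v_j=\zeta_j-z_j$ we have
$$
v_{-m}^c\le-\tfrac34,\qquad |v^s_{-m}|\le\tfrac12,\qquad v_n^c\ge0.35,\qquad |v_n^u|\le2 .
$$
In particular $v_n\notin\C$, and this contradicts Lemma \ref{l.sign}. Falling segments are excluded symmetrically.
\end{proof}

\begin{proposition}\label{p.nonzero}
If $\tau(g)>0$, then $W^u(p_g)$ meets $W^s(q_g)$. If $\tau(g)<0$, then $W^u(q_g)$ meets $W^s(p_g)$.
\end{proposition}

\begin{proof}
Assume that $\tau(g)>0$; the other case is symmetric. By Lemma \ref{l.itin} there is $\xi\in\gamma^u_g$ whose forward orbit stays in $B_1$. Put $w=\xi-u_g$ and
$$
v=\xi-s_g=w+(0,\tau(g),0).
$$
The forward orbits of $\xi$ and $s_g$ are parallel, so their differences, and in particular $v$, do not belong to $\C$.

We claim that $v^c>0$ and $|v^s|\le v^c$. This is clear if $w=0$. Otherwise $w\in\C$, because $\gamma^u_g$ is a $u$-curve. Since $v^s=w^s$, $v^u=w^u$ and $v\notin\C$, we must have
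$$
10|v^c|\ge|w^u|>10\max\{|w^s|,|w^c|\}.
$$
So $|v^s|<|v^c|$, and $\tau(g)=v^c-w^c$ has the sign of $v^c$. The claim follows.

By Lemma \ref{l.sign}, the difference $t(g^j(\xi))-t(g^j(s_g))$ stays positive and grows exponentially until the orbit of $\xi$ leaves $B_0$. Hence this orbit meets $\{t\ge1\}$. By Lemma \ref{l.conv}, $W^u(a_g)$ meets $W^s(q_g)$ transversally at $\xi$. Lemmas \ref{l.itin} and \ref{l.conv}, applied to $\Gamma_g^-$, show that $W^u(p_g)$ meets $W^s(a_g)$ transversally. The inclination lemma now gives $W^u(p_g)\cap W^s(q_g)\neq\emptyset$.
\end{proof}

\section{Proofs of the main results}\label{s.main}

\begin{proof}[Proof of Theorem \ref{TA}]
Apply Proposition \ref{p.ks} to $f_0$ and to $Z=\{a,b\}\cup\Orb(z)$. We get a $C^\infty$ diffeomorphism $f\in\U$, arbitrarily close to $f_0$, which has only hyperbolic periodic points and coincides with $f_0$ on $Z$. The orbit of $z$ is unchanged, so $u_f=s_f=z$ and $\tau(f)=0$. By Proposition \ref{p.zero}, the non-periodic point $z$ belongs to $H(p_f,f)\cap H(q_f,f)$.

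The sets $V^-$ and $V^+$ are neighborhoods of $p_f$ and $q_f$, and all elements of $\U$ are admissible. So $p_f$ and $q_f$ are incompatible, by Corollary \ref{c.oneway}. For $g\in\U$, a heteroclinic cycle between $p_g$ and $q_g$ would provide an orbit from $V^-$ to $V^+$ and an orbit from $V^+$ to $V^-$. Hence there is none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
The two homoclinic classes are transitive and have a common point, so their union is chain transitive. Let $V_p,V_q$ be open neighborhoods as in Definition \ref{d.inc}. A periodic orbit close to $\Lambda$ meets both of them. An ergodic measure close to $\frac12(\delta_p+\delta_q)$ gives positive mass to both, so almost every forward orbit visits each of them infinitely often. In either case $g_n$ has an orbit from $V_p$ to $V_q$ and an orbit from $V_q$ to $V_p$. This is impossible for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TC}]
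For Item (\ref{C1}), take $\U$ and $\tau$ from Subsection \ref{ss.split}. The saddles $p_g,q_g$ are incompatible by Corollary \ref{c.oneway}. An orbit in $W^u(p_g)\cap W^s(q_g)$ contains a rising segment, and an orbit in $W^u(q_g)\cap W^s(p_g)$ contains a falling one. If $\tau(g)\neq0$, Proposition \ref{p.nonzero} gives one of these intersections and Theorem \ref{t.oneway} excludes the other. If $\tau(g)=0$, Proposition \ref{p.zero} excludes both and provides a non-periodic point in the two classes. The last assertion follows from Lemma \ref{l.arc} and the continuity of $\tau$.

\smallskip
For Item (\ref{C2}) we follow the construction of \cite{BD02}. Let $\mathcal O$ be as in Proposition \ref{p.id} and let $\mathcal V\subset\mathcal O$ be a non-empty open set. Some element of $\mathcal V$ has a periodic point, of period $n$ say, with derivative the identity at the period. Linearizing the return map in a small neighborhood of this point, we obtain $g_0\in\mathcal V$ and a closed round ball $Q$ in a chart, such that $Q,g_0(Q),\dots,g_0^{n-1}(Q)$ are pairwise disjoint and $g_0^n={\rm Id}$ on $Q$.

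For a large integer $m$, let $\rho$ be a diffeomorphism supported in ${\rm int}\,Q$ which is a rotation of angle $2\pi/m$ on a fixed smaller concentric ball. We can take $\rho\to{\rm Id}$ in the $C^1$-topology as $m\to\infty$. Inside the smaller ball choose a closed ball $W$ whose images $W_j=\rho^j(W)$, $0\le j<m$, are pairwise disjoint. Let $(\Phi_r)$ be the isotopy used in Section \ref{s.model}, and let $L$ be a contracting similarity which sends $D$ and the support of this isotopy into ${\rm int}\,W$. Define $\Psi$ to be the identity outside the balls $W_j$, and
$$
\Psi=\rho^j\circ L\circ\Phi_{(j+1)/m}\circ\Phi_{j/m}^{-1}\circ L^{-1}\circ\rho^{-j}\quad\textrm{on }W_j .
$$
The maps $\Phi_{(j+1)/m}\circ\Phi_{j/m}^{-1}$ tend to the identity in the $C^1$-topology, uniformly in $j$. Conjugation by a contracting similarity does not increase the Euclidean $C^1$-distance to the identity. Hence $g_1=g_0\circ\rho\circ\Psi$ belongs to $\mathcal V$ for large $m$.

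Put $N=nm$. On $W$ we have $g_1^N=L\circ\Phi_1\circ L^{-1}$. Using $L$ as the chart of Section \ref{s.model}, we see that $g_1^N$ coincides with $F$ on $D$, while $g_1^j(D)\cap D=\emptyset$ for $0<j<N$. Apply Proposition \ref{p.ks} to $g_1$ and to the union of the $g_1$-orbits of $a$, $b$ and $z$. We get $g\in\mathcal V$ with only hyperbolic periodic points, such that $g^N$ satisfies the conditions of Subsection \ref{ss.split}, $\tau(g^N)=0$, and $g^j(D)\cap D=\emptyset$ for $0<j<N$.

By Proposition \ref{p.zero}, the homoclinic classes of the continuations of $p$ and $q$ share a non-periodic point. For every $h$ close to $g$, the map $h^N$ is admissible, and an orbit of $h$ starting in $D$ returns to $D$ only at multiples of $N$. So Corollary \ref{c.oneway}, applied to $h^N$, shows that these two saddles are incompatible for $g$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{p.ks}}\label{appendix}

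Let $\X$ be the set of $g\in\Diff^r(M)$ which coincide with $f$ on $Z$ and for which the periodic points in $Z$ are hyperbolic. It is an open subset of a closed subset of $\Diff^r(M)$, hence a Baire space, and it contains $f$. Let $\X_n$ be the set of $g\in\X$ such that all fixed points of $g^n$ are hyperbolic. It is open in $\X$. By Baire's theorem, it is enough to prove that each $\X_n$ is dense in $\X$.

Let $g\in\X$ and $P=\Fix(g^n)\setminus Z$. The finitely many points of $\Fix(g^n)\cap Z$ are hyperbolic, hence isolated in $\Fix(g^n)$. So $P$ is a compact invariant set disjoint from $Z$. Choose a compact neighborhood $W$ of $P$ disjoint from $Z$.

By the Kupka--Smale theorem, $g$ is the $C^r$-limit of diffeomorphisms $g_i$ having only hyperbolic periodic points. Interpolating between $g$ and $g_i$ with the exponential map and a fixed bump function, we obtain for large $i$ diffeomorphisms $h_i$ which converge to $g$ in the $C^r$-topology, with $h_i=g_i$ on $W$ and $h_i=g$ on a fixed neighborhood of $Z$. In particular $h_i\in\X$.

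For large $i$, every fixed point of $h_i^n$ is close to $\Fix(g^n)$. If it is close to a point of $\Fix(g^n)\cap Z$, it equals that point, since $h_i^n=g^n$ nearby. If it is close to $P$, its whole orbit lies in ${\rm int}\,W$, so it is a periodic orbit of $g_i$ with the same derivative. In both cases it is hyperbolic. Thus $h_i\in\X_n$ for large $i$, and the proposition is proved. \qed

\end{document}
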